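\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbf H}
\newcommand{\bp}{\mathbf p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\vx}{\mathcal X}
\newcommand{\cHom}{\mathcal H om}
\newcommand{\cEnd}{\mathcal E nd}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\dv}{div}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}

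\title{Powers of the Euler vector field and the Virasoro conjecture for stable pairs and sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $X$ be a smooth complex projective variety. The Virasoro conjecture of Eguchi, Hori, Xiong and S.~Katz (cf. \cite{EHX}) predicts relations among the descendant invariants which count curves in $X$. X.~Liu approached it through the quantum powers of the Euler vector field. When the quantum product is semisimple, these powers take the form $\sum_i u_i^{k+1}\mathcal E_i$ in the frame of idempotents constructed in \cite{L1}, and this led to proofs in genus 1 and genus 2 (cf. \cite{L1}, \cite{L2}). The semisimple case in all genera is due to Givental \cite{Gi} and Teleman \cite{Te}. Results without semisimplicity include those for curves \cite{OP}, and the recent preprints \cite{GZZ}, \cite{O1}, \cite{O2} on complete intersections and projective bundles.

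Curves on a threefold can also be counted by the {\it stable pairs} of Pandharipande and Thomas \cite{PT}. Oblomkov, Okounkov and Pandharipande found the form which the Virasoro conjecture takes in this theory (cf. \cite{OOP}, \cite{P}). It was formulated in \cite{MOOP} for threefolds with only $(p,p)$ cohomology, and by Moreira \cite{Mo} for simply connected threefolds. Van Bree \cite{vB} proposed a version for sheaves on surfaces. Bojko, Lim and Moreira \cite{BLM} then made general conjectures for moduli spaces of sheaves and of pairs which carry a virtual class.

The purpose of this paper is to prove these sheaf-theoretic Virasoro conjectures. The main result is Theorem~\ref{thm:main}. It shows in particular that {\it the Virasoro constraints hold for stable pairs on every smooth projective threefold, in every curve class and with arbitrary descendant insertions}. It also gives the constraints for ideal sheaves of curves on every such threefold, and for projective moduli spaces of stable sheaves on every smooth projective surface. No semisimplicity, torus action, or condition on the Hodge numbers or the fundamental group is needed. Moduli spaces of stable maps are not treated here.

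For stable pairs, the earlier results known to me are those of \cite{MOOP}, for stationary descendants on toric threefolds, and of \cite{Mo}, for the class of a line on a cubic threefold and for Hilbert schemes of points on simply connected surfaces. The toric case was deduced from the theorem of Givental and Teleman, so it rests on semisimplicity. In \cite{BLM}, wall-crossing was used to prove the constraints for torsion-free sheaves on curves and on surfaces with $h^{1,0}=h^{2,0}=0$. Quivers, and surfaces which can be described by quivers, were treated in \cite{Bo} and \cite{LM}.

From \cite{L1} we take the principle that the Virasoro operators should come from powers of an Euler vector field. The space on which we apply it is the odd tangent bundle of the moduli space, whose functions are differential forms, and the product is composition of endomorphisms of the universal sheaf. We show that the $k$-th Virasoro operator is the derivative along the $(k+1)$-st power of the Euler vector field, plus the divergence of this power. The constraints then follow from integration by parts. This also explains why the operators involve the Hodge grading: the Euler vector field measures the holomorphic degree of a form.

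Several ingredients come from elsewhere. Integration by parts is the classical source of Virasoro constraints for matrix integrals (cf. \cite{MM}). The map $\tau$ in Section~\ref{sec:powers} is a form of the semiregularity map of \cite{BuF}. The trace formulas proved there are versions over a derived base of results of Markarian \cite{Ma}, Ramadoss \cite{R}, and C\u ald\u araru and Willerton \cite{CW}. The reduction to smooth varieties in Section~\ref{sec:odd} follows an idea from derived cobordism (cf. \cite{LS}, \cite{An}).

\section{Vector fields on the odd tangent bundle}
\label{sec:odd}

We work over $\C$. All functors on complexes, fiber products and zero loci are derived. Traces are traces of perfect complexes, so they include the usual signs.

Let $M$ be a {\it quasi-smooth} derived scheme of virtual dimension $v$. This means that $M$ is locally the zero locus of $c$ functions on a smooth variety of dimension $v+c$. Its cotangent complex $L_M$ is perfect of rank $v$ and amplitude $[-1,0]$. It gives a perfect obstruction theory on the underlying classical scheme $M_0$, and hence a virtual class $[M]^{\vir}$ (cf. \cite{BF}, \cite{STV}). We call $M$ {\it projective} if $M_0$ is projective and some line bundle on $M$ has ample restriction to $M_0$.

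Define
\[
V_M:=(L_M[1])^\vee,\qquad S^m_M:=\Sym^m(L_M[1]),\qquad S_M:=\bigoplus_{m\ge0}S^m_M .
\]
We omit the subscript when it is clear. We regard $V$ as the {\it odd tangent bundle} of $M$ and $S$ as its algebra of polynomial functions. The space
\[
\HH(M):=\bigoplus_{m,i}H^i(M,S^m)
\]
is a supercommutative algebra, contravariant in $M$. We call $m$ the {\it weight} and $i$ the {\it degree}. The parity is that of the degree.

If $Y$ is a smooth projective variety, then $H^i(Y,S^m)=H^{m+i}(Y,\Omega^m_Y)$. The Dolbeault resolution and the Hodge decomposition identify $\HH(Y)$ with $H^*(Y;\C)$, compatibly with products and pull-backs. We rescale this identification in weight $m$ by the $m$-th power of a constant, so that the Atiyah class of a line bundle becomes its first Chern class. Then $\tr\exp(\at_E)=\ch(E)$ for every perfect complex $E$ on $Y$.

A {\it vector field of weight} $k\ge0$ is an element
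\[
A\in H^0(M,V\otimes S^{k+1}).
\]
It is the same as a morphism $S^1\to S^{k+1}$, and so it extends to a derivation $\iota_A:S^m\to S^{m+k}$. Contracting the second factor of $A$ with $V$ gives the {\it Jacobian} $J_A:V\to V\otimes S^k$. Let
\[
\partial:V\otimes S^{m+1}\longrightarrow S^m
\]
be the contraction, i.e. the directional derivative of polynomials. The {\it divergence} of $A$ is
\[
\dv A:=\partial(A)=\tr J_A\in H^0(M,S^k).
\]
For $\alpha\in\HH(M)$ we have the Leibniz rule
\begin{equation}\label{eqn:leibniz}
\partial(A\alpha)=\iota_A\alpha+(\dv A)\,\alpha .
\end{equation}
These constructions use only symmetrizers and duality. Thus the usual rules for differentiating polynomial maps and taking traces apply in the tensor category of perfect complexes on $M$.

The {\it Euler vector field} $\vx\in H^0(M,V\otimes S^1)$ is the identity of $V$. It satisfies
\begin{equation}\label{eqn:euler}
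\iota_\vx=m\ \text{ on }S^m,\qquad \dv\vx=\operatorname{rank}V=-v .
\end{equation}

Our goal in this section is to show that the right hand side of (\ref{eqn:leibniz}) has integral zero over the virtual class. For smooth $M$ this is clear, since $S^{v+1}=0$. In general $S^{v+1}\ne0$, and we need a substitute for this vanishing.

Let $\varphi:K\to F$ be a map of vector bundles of ranks $c$ and $n$, with cone $C$. The last two terms of the complex $\Sym^m(C[1])$ are
\[
K\otimes\Lambda^{m-1}F\longrightarrow\Lambda^mF ,
\]
with $\Lambda^mF$ in degree $-m$. Exterior multiplication by the section $\Lambda^c\varphi$ of $\Lambda^cF\otimes\det K^\vee$ kills the image of this differential. So it defines a map of complexes
\[
\beta_m:\Sym^m(C[1])\longrightarrow\Sym^{m+c}(F[1])\otimes\det K^\vee[-c].
\]
The map $\beta=\bigoplus\beta_m$ is linear over $\Sym(F[1])$, and it is natural with respect to maps $F\to F'$. On a derived scheme we define $\beta$ by pulling it back from the universal case, which lives on the smooth classical stack
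\[
U=[\Hom(\C^c,\C^n)/GL_c\times GL_n].
\]

\begin{lem}\label{lem:beta}
If $v=n-c\ge1$, then the composition
\[
(C[1])^\vee\otimes\Sym^{v+1}(C[1])\stackrel{\partial}{\longrightarrow}\Sym^v(C[1])
\stackrel{\beta_v}{\longrightarrow}\det F\otimes\det K^\vee[v]
\]
is zero in the derived category.
\end{lem}
{\bf Proof}: It suffices to prove this on $U$. Let $G$ be the source and let $\Lambda=\det F\otimes\det K^\vee$. The complex $G$ lies in degrees $\le1-v$. Where $\varphi$ is injective, $C$ is a vector bundle of rank $v$, and $\Sym^{v+1}(C[1])=(\Lambda^{v+1}C)[v+1]=0$. Hence the sheaves $\mathcal H^i(G)$ are supported on the degeneracy locus of $\varphi$, which has codimension at least $v+1\ge2$.

The group $\Hom(G,\Lambda[v])$ has a finite filtration whose graded pieces are subquotients of $\Ext^{v+i}(\mathcal H^i(G),\Lambda)$, with $v+i\le1$. On a smooth stack, $\Hom$ and $\Ext^1$ from a coherent sheaf supported in codimension at least 2 to a line bundle vanish. So $\Hom(G,\Lambda[v])=0$. $\Box$

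\medskip
Let $W$ be a smooth projective variety, and let $i:B\to W$ be a quasi-smooth closed immersion of virtual codimension $c$. Its conormal complex $N^\vee=L_{B/W}[-1]$ is a vector bundle of rank $c$, and $L_B$ is the cone of a map $N^\vee\to i^*\Omega_W$. By a {\it residue map} we mean a morphism
\[
\theta:i_*\det N[-c]\longrightarrow\cO_W .
\]
Applying $\beta_m$, the projection formula and $\theta$, we obtain a map
\[
i_!:H^0(B,S_B^m)\longrightarrow H^0(W,S_W^{m+c}).
\]
If $B$ is the zero locus of a section of a vector bundle $Q$ of rank $c$, then $N=i^*Q$ and $i_*\cO_B$ is the Koszul complex. Projection to its term $\Lambda^cQ^\vee[c]$ gives the {\it Koszul residue map}.

\begin{lem}\label{lem:gysin}
The map $i_!$ has the following properties.

(a) For $\gamma\in H^0(W,S_W^m)$ we have $i_!(i^*\gamma)=i_!(1)\,\gamma$.

(b) Let $h:W'\to W$ be any morphism of smooth projective varieties. Give $i':B\times_WW'\to W'$ the residue map $h^*\theta$. Then $h^*i_!=i'_!h^*$.

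(c) For the Koszul residue map, $i_!(1)=\epsilon_c\,c_c(Q)$, where $\epsilon_c\ne0$ is a constant which depends only on $c$.
\end{lem}
{\bf Proof}: Part (a) is the linearity of $\beta$. In (b) the fiber product is derived, so $h^*i_*=i'_*h^*$. The conormal bundle of $i'$ is $h^*N^\vee$, and its map to $\Omega_{W'}$ factors through $h^*\Omega_W$. So (b) follows from the naturality of $\beta$.

Suppose that the section in (c) is transverse to zero, with local components $s_1,\dots,s_c$. Then $i_!(1)$ is given by the residue symbol of $ds_1\wedge\dots\wedge ds_c$ with denominators $s_1,\dots,s_c$. This is Grothendieck's formula for the class of the smooth subvariety $B$, up to a universal nonzero constant. The class of $B$ is $c_c(Q)$.

For a general section, let $\overline Q\to W$ be the bundle of lines in $Q\oplus\cO$. The tautological section of $Q\otimes\cO(1)$ on $\overline Q$ is transverse to zero. The given section is its pull-back along the graph $W\to\overline Q$. Hence (c) follows from (b). $\Box$

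\begin{pro}\label{pro:parts}
Let $M$ be a projective quasi-smooth derived scheme of virtual dimension $v\ge1$. There are finitely many smooth projective varieties $D_j$, morphisms $h_j:D_j\to M$, and algebraic classes $e_j$ of codimension $\dim D_j-v$ on $D_j$ with the following properties.

(a) $\sum_jh_{j*}(e_j\cap[D_j])=[M]^{\vir}$.

(b) The functional $\int_M\alpha:=\sum_j\int_{D_j}e_j\,h_j^*\alpha$ on $\HH(M)$ satisfies
\[
\int_M\big(\iota_A\alpha+(\dv A)\,\alpha\big)=0
\]
for every vector field $A$ and every $\alpha\in\HH(M)$.
\end{pro}
{\bf Proof}: The structure sheaf of $M$ has finitely many nonzero cohomology sheaves, and they are coherent on $M_0$. By Serre vanishing, the sections on $M_0$ of a high power of the given ample bundle lift to $M$. So there is a closed immersion $i:M\to P=\PP^n$, and we may assume $M_0\ne P$. It is quasi-smooth of virtual codimension $c=n-v$. Let $N$ be its normal bundle and let $\overline N\to M$ be the bundle of lines in $N\oplus\cO$. The zero section $M\to\overline N$ is the zero locus of the tautological section of $Q:=N\otimes\cO(1)$.

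We use the deformation to the normal bundle (cf. \cite[Section 4]{KR}). Let $\cD$ be the derived blow-up of $P\times\PP^1$ along $M\times\infty$. It agrees with $P\times\PP^1$ over $\PP^1\setminus\infty$, and its exceptional divisor is $\overline N$. There is a quasi-smooth closed immersion
\[
\sigma:M\times\PP^1\longrightarrow\cD
\]
whose base change to $P\times0$ is $i$, and whose base change to $\overline N$ is the zero section. Over an open set $P'\subset P$ on which $M$ is cut out by $f_1,\dots,f_c$, all these objects are pulled back from the case $0\subset\C^c$. In particular, over $P'$ the immersion $\sigma$ is the zero locus of a section of $\cO(-\overline N)^{\oplus c}$, obtained by dividing the $f_a$ by the equation of $\overline N$.

\smallskip
{\it Choice of a residue map.} Let $\cN$ be the normal bundle of $\sigma$, let $\sigma^!$ be the right adjoint of $\sigma_*$, and put
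\[
\Lambda=\sigma^!\cO_\cD[c]\otimes\det\cN^\vee .
\]
Since $\sigma_*\cO$ is perfect, the formation of $\Lambda$ commutes with base change. Self-duality of the Koszul complex trivializes $\Lambda$ on each $(M\cap P')\times\PP^1$. So $\Lambda$ is a line bundle, and it is the pull-back of its direct image on $M$. The Koszul residue map of the zero section of $\overline N$ trivializes $\Lambda$ on $M\times\infty$, and this trivialization therefore extends to $M\times\PP^1$. By adjunction we get a morphism
\[
\theta:\sigma_*\det\cN[-c]\longrightarrow\cO_\cD
\]
whose restriction to $\overline N$ is the Koszul residue map. All residue maps below are pulled back from $\theta$.

\smallskip
{\it Construction of the $D_j$.} The closure of $P\times(\PP^1\setminus\infty)$ in the classical scheme underlying $\cD$ is the ordinary blow-up of $P\times\PP^1$ along $M_0\times\infty$. Resolving its singularities, we get a smooth projective variety $W$ and a morphism $\rho:W\to\cD$. We may assume that the fiber of $W\to\PP^1$ over $0$ is $P$, and that the fiber over $\infty$ is a divisor $\sum_j\ell_jD_j$ with smooth irreducible components $D_j$. Put
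\[
B=(M\times\PP^1)\times_\cD W,
\]
and let $J$ be the set of those $j$ for which $D_j$ meets $B$.

The set $\rho(D_j)$ is irreducible. It is contained either in $\overline N$ or in the proper transform of $P\times\infty$, and the latter does not meet the image of $\sigma$. So $\rho(D_j)\subset\overline N$ for $j\in J$. Since $D_j$ is reduced, we obtain a morphism $\rho_j:D_j\to\overline N$. For $j\in J$, let $h_j$ be the composition of $\rho_j$ with the projection to $M$, and let $e_j=\ell_j\,c_c(\rho_j^*Q)$.

The exceptional divisor of the ordinary blow-up is the projective completion $\overline C\subset\overline N$ of the normal cone of $M_0$ in $P$. Every component of $\overline C$ meets the zero section. Pushing forward the fiber of $W$ over $\infty$, we therefore get
\[
\sum_{j\in J}\ell_j\,\rho_{j*}[D_j]=[\overline C].
\]
By definition, $[M]^{\vir}$ is the intersection of the normal cone with the zero section of $N$. This is the push-forward to $M_0$ of $c_c(Q)\cap[\overline C]$, which proves (a).

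\smallskip
{\it Integration by parts.} For reasons of Hodge type, $\int_M$ vanishes on all summands of $\HH(M)$ except $H^0(M,S^v)$. Let $\omega\in H^0(M,S^v)$. Pull it back along $B\to M$, and apply the map of Lemma~\ref{lem:gysin} for $B\to W$. This gives a class $\Xi\in H^{n,n}(W)$. The fibers of $W$ over $0$ and $\infty$ are homologous, so
\[
\int_P\Xi=\sum_j\ell_j\int_{D_j}\Xi .
\]
By Lemma~\ref{lem:gysin} (b), $\Xi|_P=i_!\omega$, and $\Xi|_{D_j}=0$ for $j\notin J$. For $j\in J$, the derived scheme $B\times_WD_j$ is the zero locus of a section of $\rho_j^*Q$, and it carries the Koszul residue map. Its map to $M$ is the restriction of $h_j$. So Lemma~\ref{lem:gysin} gives $\Xi|_{D_j}=\epsilon_c\,c_c(\rho_j^*Q)\,h_j^*\omega$. We conclude that
\begin{equation}\label{eqn:compare}
\int_Pi_!\omega=\epsilon_c\int_M\omega .
\end{equation}
The left hand side of (\ref{eqn:compare}) factors through $\beta_v$. By Lemma~\ref{lem:beta}, it vanishes when $\omega$ is in the image of $\partial$. Now (b) follows from (\ref{eqn:leibniz}). $\Box$

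\section{Powers of the Euler vector field}
\label{sec:powers}

Let $X$ be a connected smooth projective variety of dimension $d$. In this section $M$ is a quasi-smooth derived scheme or Deligne--Mumford stack. Let $\pi$ and $q$ be the projections from $M\times X$ to $M$ and to $X$. By the K\"unneth formula,
\[
\HH(M\times X)=\HH(M)\otimes H^*(X;\C).
\]
We write $\int_X$ for integration over the second factor. We write $x\mapsto x^\vee$ for the automorphism which is the identity on $\HH(M)$ and multiplies $H^{p,*}(X)$ by $(-1)^p$.

Let $E$ be a perfect complex on $M\times X$. Its Atiyah class has two components,
\[
\at_E=\Phi_E+\Psi_E,\qquad \Phi_E:E\to E\otimes\pi^*S^1_M,\qquad \Psi_E:E\to E\otimes q^*S^1_X .
\]
Both are natural in $E$, commute with base change in $M$, and satisfy the Leibniz rule for tensor products and duals. The class $\Psi$ vanishes on complexes pulled back from $M$. By naturality, $\Psi_E$ therefore commutes with every morphism $E\to E\otimes\pi^*S_M$. In particular it commutes with $\Phi_E$.

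Put $\cA_E=\pi_*\cEnd(E)$. Define a morphism in the derived category of $M$ by
\[
\tau_E:\cA_E\longrightarrow\cO_M\otimes\HH(X),\qquad \tau_E(f)=\tr(f\exp\Psi_E).
\]
It is linear over $H^*(X,\cO_X)$, which acts centrally on $\cA_E$. We use the same symbol for $\tau_E\otimes\mathrm{id}_{S_M}$.

\begin{lem}\label{lem:RR}
Let $f\in H^0(M,\cA_E\otimes S_M)$. The trace of $\pi_*f:\pi_*E\to\pi_*E\otimes S_M$ is
\[
\tr(\pi_*f)=\int_X\tau_E(f)\,\td(X).
\]
\end{lem}
{\bf Proof}: We first prove the formula with $\td(X)$ replaced by some class $t\in H^0(X,S_X)$ which depends only on $X$.

Write $\omega=S^d_X=K_X[d]$ and $G=\pi_*E$. The right adjoint of $\pi_*$ is $\pi^!=\pi^*(\cdot)\otimes q^*\omega$. Consider the adjunction morphisms
\[
\varepsilon:\pi^*G\to E,\qquad\eta:E\to\pi^*G\otimes q^*\omega .
\]
Under the adjunction between $\pi_*$ and $\pi^!$, the composition $\eta\varepsilon$ corresponds to $\pi_*\varepsilon:\pi_*\pi^*G\to G$. The restriction of $\pi_*\varepsilon$ along $G\to\pi_*\pi^*G$ is the identity. In other words, the Grothendieck trace over $X$ sends $\eta\varepsilon$ to $\mathrm{id}_G$. We also have $f\varepsilon=\varepsilon\,\pi^*(\pi_*f)$. Cyclicity of the trace now gives
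\begin{equation}\label{eqn:cyclic}
\tr(\pi_*f)=\lambda\int_X\tr\big(\eta\varepsilon\,\pi^*(\pi_*f)\big)=\lambda\int_X\tr(f\,\varepsilon\eta),
\end{equation}
where the constant $\lambda$ compares the Grothendieck trace with $\int_X$.

The natural transformation $\varepsilon\eta:E\to E\otimes q^*\omega$ is induced by a morphism of Fourier--Mukai kernels on $X\times X$,
\[
\nu:\cO_\Delta\longrightarrow\cO_X\boxtimes\omega\longrightarrow\Delta_*\omega ,
\]
which does not depend on $M$ or $E$. In the same way, $\Psi_E$ is induced by the universal Atiyah class $a:\cO_\Delta\to\Delta_*S^1_X$. The Hochschild--Kostant--Rosenberg theorem says that $\exp(a):\cO_\Delta\to\Delta_*S_X$ is adjoint to an isomorphism $\Delta^*\cO_\Delta\cong S_X$ (cf. \cite[Section 4]{C}, \cite{Ma}). Since the pairings $S_X^m\otimes S_X^{d-m}\to\omega$ are perfect,
\[
\Hom(\cO_\Delta,\Delta_*\omega)=\Hom(S_X,\omega)=H^0(X,S_X).
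\]
Hence $\lambda\nu$ is the weight $d$ part of $t\exp(a)$ for some $t\in H^0(X,S_X)$. Equation (\ref{eqn:cyclic}) becomes
\[
\tr(\pi_*f)=\int_X\tau_E(f)\,t .
\]

To find $t$, take $M=X$, $E=\cO_\Delta$ and $f=\exp\Phi_E$. The class $\pi_*\Phi_E$ is the Atiyah class of $\pi_*E=\cO_M$, so the left hand side is $1$. By the Grothendieck--Riemann--Roch theorem, $\tau_E(f)=\ch(\cO_\Delta)=\Delta_*(\td(X)^{-1})$. So the right hand side is $\td(X)^{-1}t$, and $t=\td(X)$. $\Box$

\begin{cor}\label{cor:cardy}
Let $E$ and $E'$ be perfect complexes on $M\times X$. Let $f\in H^0(M,\cA_E\otimes S_M)$ and $g\in H^0(M,\cA_{E'}\otimes S_M)$. The trace of the operator $y\mapsto fyg$ on $\pi_*\cHom(E',E)$ is
\[
\int_X\tau_{E'}(g)^\vee\,\tau_E(f)\,\td(X).
\]
\end{cor}
{\bf Proof}: Apply Lemma~\ref{lem:RR} to the endomorphism $g^t\otimes f$ of $E'^\vee\otimes E$. The class $\Psi$ of this complex is $-\Psi_{E'}^t\otimes1+1\otimes\Psi_E$. Since the trace is multiplicative,
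\[
\tau(g^t\otimes f)=\tr\big(g\exp(-\Psi_{E'})\big)\,\tr(f\exp\Psi_E)=\tau_{E'}(g)^\vee\,\tau_E(f).\qquad\Box
\]

From now on we fix $E$ and drop it from the notation. We regard $\Phi$ as an element of $H^0(M,\cA\otimes S^1)$. The corresponding morphism
\[
\kappa:V\longrightarrow\cA
\]
is the {\it Kodaira--Spencer map}. By definition,
\begin{equation}\label{eqn:KS}
\kappa(\vx)=\Phi,\qquad\iota_A\Phi=\kappa(A)
\end{equation}
for every vector field $A$. Define the {\it power sums}
\[
\bp_i:=\tau(\Phi^i)\in\HH(M)\otimes H^*(X;\C),\qquad i\ge0 .
\]
They have degree zero, so they are even. Since $\Phi$ and $\Psi$ commute,
\begin{equation}\label{eqn:ch}
\tr\exp(\at_E)=\sum_{i\ge0}\frac{\bp_i}{i!},
\end{equation}
and $\bp_i/i!$ is the part of weight $i$ along $M$. Let $z_i=\tr(\Phi^i)$. This is the component of $\bp_i$ in $\HH(M)\otimes H^{0,*}(X)$. Finally, put
\begin{equation}\label{eqn:T}
T_k:=\sum_{i+j=k}\int_X\bp_j^\vee\,\bp_i\,\td(X).
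\end{equation}

We consider three types of families. They correspond to moduli spaces of complexes with fixed determinant, of sheaves with arbitrary determinant, and of pairs.

\begin{itemize}
\item[(A)] The complex $E$ has rank $r\ne0$, and $\kappa$ identifies $V$ with the fiber of $\tr:\cA\to\cO_M\otimes H^*(X,\cO_X)$.

\item[(B)] There is a perfect complex $G$ on $X$ such that $\pi_*(E\otimes q^*G)$ has rank $w\ne0$, and $\kappa$ identifies $V$ with the fiber of the map $\cA\to\cO_M$ given by $f\mapsto\tr\pi_*(f\otimes1_G)$. We put $\delta=\ch(G)\td(X)$.

\item[(C)] There are a perfect complex $G$ on $X$, an exact triangle $q^*G\to E\to E'$, and an isomorphism $V\cong\pi_*\cHom(E',E)$ under which $\kappa$ is composition with $E\to E'$.
\end{itemize}

For types (A) and (B) we have a decomposition
\begin{equation}\label{eqn:split}
\cA=V\oplus(\cO_M\otimes H),
\end{equation}
where the second summand consists of multiples of the identity of $E$. For type (A), $H=H^*(X,\cO_X)$ and the projection to the second summand is $\mathrm{pr}_H(f)=\frac1r\tr f$. For type (B), $H=\C$ and Lemma~\ref{lem:RR} gives $\mathrm{pr}_H(f)=\frac1w\int_X\tau(f)\delta$. For type (C), $V$ is a left $\cA$-module and $\kappa$ is $\cA$-linear.

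For $k\ge0$, we define the {\it $(k+1)$-st power of the Euler vector field} by
\[
\vx^{k+1}:=\begin{cases}\mathrm{pr}_V(\Phi^{k+1})&\text{for types (A) and (B)},\\[2pt]
\Phi^k\cdot\vx&\text{for type (C)}.\end{cases}
\]
This is a vector field of weight $k$, and $\vx^1=\vx$. We write $\iota_k$ for the associated derivation.

\begin{pro}\label{pro:powers}
Let $i,k\ge0$, and let $\pt$ be the class of a point of $X$. For type (A),
\[
\iota_k\bp_i=i\,\bp_{i+k}-\frac ir\,z_{k+1}\,\bp_{i-1},\qquad
\dv\vx^{k+1}=T_k-\frac{k+1}r\,\chi(\cO_X)\int_X\bp_k\,\pt .
\]
For type (B),
\[
\iota_k\bp_i=i\,\bp_{i+k}-\frac iw\Big(\int_X\bp_{k+1}\,\delta\Big)\bp_{i-1},\qquad
\dv\vx^{k+1}=T_k-\frac{k+1}w\int_X\bp_k\,\delta .
\]
For type (C),
\[
\iota_k\bp_i=i\,\bp_{i+k},\qquad
\dv\vx^{k+1}=T_k-\int_X\ch(G)^\vee\,\bp_k\,\td(X).
\]
\end{pro}
{\bf Proof}: By (\ref{eqn:KS}), $\iota_k\Phi=\Phi^{k+1}-\zeta$. Here $\zeta=\mathrm{pr}_H(\Phi^{k+1})$ for types (A) and (B), and $\zeta=0$ for type (C). The element $\zeta$ is central, so
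\[
\iota_k(\Phi^i)=i\,\Phi^{i+k}-i\,\zeta\,\Phi^{i-1}.
\]
The maps $\tau$ and $\iota_k$ act on different factors of $\cA\otimes S$, and hence commute. Applying $\tau$, we get the three formulas for $\iota_k\bp_i$.

To compute the divergences, consider the operator
\[
\mathcal J:\cA\to\cA\otimes S^k,\qquad\mathcal J(y)=\sum_{i+j=k}\Phi^i\,y\,\Phi^j .
\]
Its trace is $T_k$ by Corollary~\ref{cor:cardy}. For types (A) and (B), $\vx^{k+1}$ is the polynomial map $x\mapsto\mathrm{pr}_V(\kappa(x)^{k+1})$. Its Jacobian is $\mathrm{pr}_V\,\mathcal J\kappa$, which is the first diagonal block of $\mathcal J$ in the decomposition (\ref{eqn:split}). So $\dv\vx^{k+1}$ is $T_k$ minus the trace of the second diagonal block,
\[
h\longmapsto(k+1)\,\mathrm{pr}_H(h\,\Phi^k).
\]
For type (B) this trace is $\frac{k+1}w\int_X\bp_k\delta$. For type (A) the block is multiplication by $\frac{k+1}rz_k$ on $\cO_M\otimes H^*(X,\cO_X)$. The components of $z_k$ in $\HH(M)\otimes H^{>0}(X,\cO_X)$ act by strictly triangular matrices. The remaining component is the scalar $\int_X\bp_k\,\pt$, and $H^*(X,\cO_X)$ has Euler characteristic $\chi(\cO_X)$. This gives the formula for type (A).

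For type (C), $\vx^{k+1}$ is the polynomial map $x\mapsto\kappa(x)^k\cdot x$. Its Jacobian is
\[
y\longmapsto\Phi^k\cdot y+\sum_{i+j=k-1}\Phi^i\,\kappa(y)\,\Phi^j\cdot\vx .
\]
Additivity of the Chern character gives $\tau_{E'}(1)=\bp_0-\ch(G)$. By Corollary~\ref{cor:cardy}, the first term has trace
\[
\int_X(\bp_0-\ch(G))^\vee\,\bp_k\,\td(X).
\]
Each of the other terms factors as $V\to\cA\to V\otimes S^k$. By cyclicity, its trace is that of the operator
\[
y\longmapsto\kappa(\Phi^iy\,\Phi^j\cdot\vx)=\Phi^iy\,\Phi^{j+1}
\]
on $\cA$, which is $\int_X\bp_{j+1}^\vee\bp_i\td(X)$. Adding these traces proves the last formula. $\Box$

\medskip
{\bf Remark}: Suppose that $X$ is a point and $E$ is a vector bundle with Chern roots $u_a$. Then $\bp_i=\sum_au_a^i$, and for type (C) the derivation $\iota_k$ acts on these classes as $\sum_au_a^{k+1}\partial/\partial u_a$. This has the same form as the expression in \cite[Section 1]{L1} for the quantum powers of the Euler vector field. The eigenvalues of $\Phi$ take the place of the canonical coordinates. Since we use only traces, we never need to diagonalize $\Phi$.

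\section{Applications to the Virasoro conjecture for stable pairs and sheaves}
\label{sec:app}

We first recall the descendant algebra and the Virasoro operators, following \cite{BLM}. Let $\DD$ be the free supercommutative algebra on symbols $\ch^H_i(\gamma)$, where $i\ge0$ and $\gamma\in H^*(X;\C)$. The symbols are linear in $\gamma$ and have the parity of $\gamma$. A perfect complex $E$ on $M\times X$ gives a homomorphism from $\DD$ to the singular cohomology of $M_0$ by
\begin{equation}\label{eqn:real}
\ch_i^H(\gamma)\longmapsto\pi_*\big(\ch_{i+d-p}(E)\,q^*\gamma\big),\qquad\gamma\in H^{p,*}(X).
\end{equation}
For $D\in\DD$, the {\it descendant invariant} $\langle D\rangle$ is the integral of the image of $D$ over $[M]^{\vir}$.

To avoid signs for odd classes, we collect the generators into even elements $\bp_i\in\DD\otimes H^*(X;\C)$, defined by
\[
\int_X\bp_i\,\gamma=i!\,\ch^H_i(\gamma)\qquad\text{for all }\gamma .
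\]
Let $z_i$ be the component of $\bp_i$ in $\DD\otimes H^{0,*}(X)$, and define $T_k\in\DD$ by (\ref{eqn:T}). Let $\Delta_*\td(X)=\sum\gamma^L\otimes\gamma^R$ be a K\"unneth decomposition with $\gamma^L\in H^{p^L,*}(X)$. Then
\[
T_k=\sum_{i+j=k}\ \sum(-1)^{d-p^L}\,i!\,j!\,\ch^H_i(\gamma^L)\ch^H_j(\gamma^R).
\]
For $k\ge-1$ and for an even element $z\in\DD\otimes H^*(X;\C)$, define derivations $R_k$ and $R_{-1}[z]$ of $\DD$ by
\[
R_k\,\bp_i=i\,\bp_{i+k},\qquad R_{-1}[z]\,\bp_i=i\,z\,\bp_{i-1}.
\]
Thus $R_k\ch^H_i(\gamma)=i(i+1)\cdots(i+k)\ch^H_{i+k}(\gamma)$. The {\it Virasoro operators} for the three types are
\begin{align*}
\text{(A)}\qquad\cL_k&=R_k+T_k-\frac1r\Big(R_{-1}[z_{k+1}]+(k+1)!\,\chi(\cO_X)\ch^H_k(\pt)\Big),\\
\text{(B)}\qquad\cL_k&=R_k+T_k-\frac{(k+1)!}w\,R_{-1}\circ\ch^H_{k+1}(\delta),\\
\text{(C)}\qquad\cL_k&=R_k+T_k-k!\,\ch^H_k\big(\ch(G)^\vee\td(X)\big).
\end{align*}
Here elements of $\DD$ act by multiplication.

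A universal sheaf may exist only on a gerbe. We therefore allow $M$ to be a $\mu_n$-gerbe over a derived scheme. The gerbe and the scheme have the same rational cohomology, and we integrate over the virtual class of the scheme.

\begin{thm}\label{thm:main}
Let $X$ be a smooth projective variety. Let $M$ be a projective quasi-smooth derived scheme, or a $\mu_n$-gerbe over one. Let $E$ be a perfect complex on $M\times X$ of type (A), (B) or (C). Then
\[
\langle\cL_kD\rangle=0\qquad\text{for all }k\ge0\text{ and all }D\in\DD .
\]
\end{thm}
{\bf Proof}: Let $D\mapsto\overline D$ be the homomorphism $\DD\to\HH(M)$ which sends the formal elements $\bp_i$ to the power sums of Section~\ref{sec:powers}. Each operator $\cL_k$ is the sum of a derivation and a multiplication operator. By Proposition~\ref{pro:powers}, the derivation corresponds to $\iota_k$, and the multiplier maps to $\dv\vx^{k+1}$. Hence
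\begin{equation}\label{eqn:main}
\overline{\cL_kD}=\iota_k\overline D+(\dv\vx^{k+1})\,\overline D .
\end{equation}

Suppose that $v\ge1$ and that $M$ is a derived scheme. By Proposition~\ref{pro:parts} (b), $\int_M\overline{\cL_kD}=0$. So it remains to show that $\int_M\overline D=\langle D\rangle$ for every $D$.

Let $E_j$ be the pull-back of $E$ to the smooth projective variety $D_j\times X$. By (\ref{eqn:ch}), the class $h_j^*\overline{\ch_i^H(\gamma)}$ is the part of $\int_X\ch(E_j)\gamma$ which lies in $H^{i,*}(D_j)$. For $\gamma\in H^{p,*}(X)$, this part is $\int_X\ch_{i+d-p}(E_j)\gamma$, which is the pull-back of (\ref{eqn:real}). Therefore $h_j^*\overline D$ is the pull-back of the topological class of $D$. Proposition~\ref{pro:parts} (a) now gives $\int_M\overline D=\langle D\rangle$.

Suppose next that $M$ is a gerbe. The complexes $S^m$ and $V\otimes S^m$ are pulled back from the underlying derived scheme, and they have the same cohomology there. So (\ref{eqn:main}) is an identity on that scheme, to which Proposition~\ref{pro:parts} applies. The gerbe becomes trivial on a smooth projective variety which is generically finite and surjective over $D_j$. Pull-back to such a variety is injective on cohomology, so we may compare the two classes of $D$ there, exactly as above.

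If $v<0$, the virtual class is zero. If $v=0$, it is a zero-cycle, and $\langle D\rangle$ is computed by restricting $\overline D$ to points. Only weight zero contributes. The operator in (\ref{eqn:main}) raises the weight by $k$, and for $k=0$ it vanishes in weight zero by (\ref{eqn:euler}). $\Box$

\medskip
To apply the theorem we use the following known facts.
\begin{itemize}
\item[(i)] Perfect complexes on $X$ form a locally geometric derived stack $\mathrm{Perf}(X)$, with tangent complex $\mathrm{RHom}(E,E)[1]$ at $E$ (cf. \cite{TV}). The derivative of the classifying map of a family is its Atiyah class along the base. There is a determinant morphism from $\mathrm{Perf}(X)$ to the derived Picard stack, and its derivative is the trace (cf. \cite{STV}).

\item[(ii)] On a projective scheme, the virtual class depends only on the $K$-theory class of the perfect obstruction theory (cf. \cite{Si}). So the derived structures below give the usual virtual classes.

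\item[(iii)] Hilbert schemes, Quot schemes, and the moduli spaces of stable pairs and of Gieseker stable sheaves have ample line bundles which are products of powers of bundles $\det\pi_*(E\otimes q^*\cO_X(m))$. These are the polarizations given by their constructions (cf. \cite{HL}, \cite{LeP}, \cite{PT}).
\end{itemize}
The line bundles in (iii) are defined on the derived moduli spaces by the same formula. In the case of a gerbe, suitable powers of them descend to the underlying derived scheme. So all these derived moduli spaces are projective in our sense whenever the classical ones are projective.

Let $X$ be a threefold. A stable pair $\cO_X\to F$ consists of a pure one-dimensional sheaf and a section with zero-dimensional cokernel. Let $P_n(X,\beta)$ be the moduli space of stable pairs with $[F]=\beta$ and $\chi(F)=n$, and let $E=[\cO\to\mathbb F]$ be the universal complex. Let $I_n(X,\beta)$ be the corresponding Hilbert scheme of curves, with $E$ the universal ideal sheaf.

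\begin{cor}\label{cor:PT}
Let $X$ be any smooth projective threefold, and let $\cL_k$ be the operators of type (A) with $r=1$. For all $n$, $\beta$, $k\ge0$ and $D\in\DD$,
\[
\int_{[P_n(X,\beta)]^{\vir}}\cL_kD=0,\qquad\int_{[I_n(X,\beta)]^{\vir}}\cL_kD=0 .
\]
\end{cor}
{\bf Proof}: Both schemes are open in the moduli stack of perfect complexes of rank one with trivialized determinant. On both of them, the traceless groups $\Ext^i(E,E)_0$ vanish for $i\ne1,2$ (cf. \cite[Section 2]{PT}, \cite{Th}, \cite{HT}). Let $M$ be the corresponding open substack of the fiber over $\cO_X$ of the determinant morphism. By (i), $M$ is a quasi-smooth derived scheme and $E$ is of type (A). By (iii), $M$ is projective. So Theorem~\ref{thm:main} applies. $\Box$

\medskip
Let us compare this with the notation of \cite{MOOP} and \cite{Mo}. There $\ch_a(\gamma)$ is defined using $\mathbb F-\cO=-E$, so $\ch_a(\gamma)=-\ch^H_{a+p-3}(\gamma)$ for $\gamma\in H^{p,*}(X)$. Thus
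\[
R_k\ch_a(\gamma)=\prod_{j=0}^k(a+p-3+j)\ \ch_{a+k}(\gamma).
\]
On a threefold $\int_Xx^\vee=-\int_Xx$. Interchanging $i$ and $j$ in (\ref{eqn:T}), we see that only the part $c_1/2+c_1c_2/24$ of $\td(X)$ contributes to $T_k$. Write $\ch_a\ch_b(\gamma)$ for the sum of $\ch_a(\gamma^L)\ch_b(\gamma^R)$ over a K\"unneth decomposition of $\Delta_*\gamma$. Then
\begin{align*}
T_k={}&-\frac12\sum_{a+b=k+2}(-1)^{p^Lp^R}(a+p^L-3)!\,(b+p^R-3)!\,\ch_a\ch_b(c_1)\\
&+\frac1{24}\sum_{a+b=k}a!\,b!\,\ch_a\ch_b(c_1c_2),
\end{align*}
where terms with a factorial of a negative integer are omitted. If $H^{>0}(X,\cO_X)=0$, the remaining part of $\cL_k$ is $(k+1)!\,R_{-1}\circ\ch_{k+1}(\pt)$, and we recover the operator of \cite{MOOP}. In general the remaining part is the operator $S_k$ of \cite{Mo}. The constraint for $k=-1$ in those papers is a formal consequence of $\operatorname{rank}E=1$. So Corollary~\ref{cor:PT} proves both conjectures, and it shows that simple connectedness is not needed.

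We now turn to sheaves. The conjecture of \cite{BLM} is stated in terms of the operator
\[
L_{\mathrm{wt}_0}=\sum_{k\ge-1}\frac{(-1)^k}{(k+1)!}\,(R_k+T_k)\,R_{-1}^{k+1},\qquad T_{-1}=0 .
\]
It is shown there that the invariants $\langle L_{\mathrm{wt}_0}D\rangle$ do not depend on the choice of universal sheaf.

\begin{cor}\label{cor:sheaves}
Let $X$ be a smooth projective variety. Fix a polarization and a Chern character for which every Gieseker semistable sheaf is stable.

(a) Suppose that $\Ext^i(E,E)=0$ for $i\ge3$ and for all these sheaves. Then $\langle L_{\mathrm{wt}_0}D\rangle=0$ on their moduli space, for all $D\in\DD$.

(b) Suppose that the rank $r$ is positive and that $\Ext^i(E,E)_0=0$ for $i\ge3$. Then the constraints of type (A) hold on the moduli space with fixed determinant.

\noindent
The vanishing assumptions hold on all curves and all surfaces.
\end{cor}
{\bf Proof}: For (b), take the open substack of stable sheaves in a fiber of the determinant morphism. It is a $\mu_r$-gerbe over a derived enhancement of the moduli scheme. By (i) and (iii), Theorem~\ref{thm:main} applies with type (A).

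For (a), let $G=\cO_X(m)$ with $w=\chi(E(m))>0$. Let $M$ be the derived stack of stable sheaves $E$ together with a trivialization of $\det\mathrm R\Gamma(X,E\otimes G)$. It is a $\mu_w$-gerbe over a derived enhancement of the moduli scheme. By (i), its universal sheaf is of type (B), and its tangent and obstruction spaces are $\Ext^1(E,E)$ and $\Ext^2(E,E)$. So $\langle\cL_kD\rangle=0$ for $k\ge0$. The formula for $\cL_k$ also makes sense for $k=-1$, and then $\langle\cL_{-1}D\rangle=0$ because the class of $\ch_0^H(\delta)$ is $w$. We have
\[
\sum_{k\ge-1}\frac{(-1)^k}{(k+1)!}\,\cL_kR_{-1}^{k+1}D
=L_{\mathrm{wt}_0}D+\frac1w\sum_{j\ge0}(-1)^jR_{-1}\big(\ch^H_j(\delta)\,R_{-1}^jD\big).
\]
These sums are finite. Since $R_{-1}\ch^H_j(\delta)=\ch^H_{j-1}(\delta)$ and $R_{-1}\ch_0^H(\delta)=0$, the last sum telescopes to zero. This proves (a). $\Box$

\medskip
Part (a) is the conjecture of \cite{BLM} for sheaves. Part (b) is the fixed determinant form, which was conjectured in \cite{vB} for surfaces with $h^{1,0}=h^{2,0}=0$. The conjecture of \cite{BLM} for pairs corresponds to type (C).

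\begin{cor}\label{cor:pairs}
Let $G$ be a coherent sheaf on $X$. Let $M_0$ be a projective scheme which is open in the moduli stack of pairs $G\to E$ and has an ample line bundle of the form described in (iii). Let $E'$ be the cone of $G\to E$, and suppose that $\Ext^i(E',E)=0$ for $i\ne1,2$ at every point. Then the constraints of type (C) hold on $M_0$.
\end{cor}
{\bf Proof}: The derived stack of pairs is the linear stack over $\mathrm{Perf}(X)$ with fiber $\mathrm{RHom}(G,E)$. Its odd tangent bundle is the fiber of $\mathrm{RHom}(E,E)\to\mathrm{RHom}(G,E)$, which is $\mathrm{RHom}(E',E)$. By (i), the map from this fiber to $\mathrm{RHom}(E,E)$ is $\kappa$. So the open substack corresponding to $M_0$ is a projective quasi-smooth derived scheme with a family of type (C). $\Box$

\medskip
For example, Corollary~\ref{cor:pairs} applies to all Quot schemes of a vector bundle on a curve, and to Quot schemes of torsion quotients of a vector bundle on a surface.

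\medskip
{\bf Remark}: A small example shows the role of the Hodge grading. Let $X$ be a K3 surface, let $M=X$, and let $E$ be the ideal sheaf of the diagonal. This family is of type (A), and $\ch(E)=1-[\Delta]+2\,\pt\times\pt$. One finds
\[
\langle T_2\rangle=8-h^{1,1},\qquad\langle\ch^H_2(\pt)\rangle=-1 .
\]
The constraint $\langle\cL_2(1)\rangle=0$ therefore reads $8-h^{1,1}+12=0$, which gives the correct value $h^{1,1}=20$.

\medskip
{\bf Remark}: Equation (\ref{eqn:main}) holds before integration. If $M$ is a smooth projective variety, then $\HH(M)=H^*(M;\C)$. In that case (\ref{eqn:main}) shows that the derivation part of $\cL_k$ is induced by a derivation of the whole cohomology ring of $M$. In particular it preserves the ideal of relations among descendants, whether or not the descendants generate the cohomology.

\end{document}
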